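# The existence of cyclic Steiner systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that cyclic Steiner systems $S(t,k,n)$ exist for all $k>t\ge2$ and all large $n$ in an explicit arithmetic progression. For $t=2$ and $t=3$ and every $k$, we determine exactly the large orders for which they exist. In particular, cyclic and rotational Steiner quadruple systems exist for all large admissible orders. These results follow from an existence theorem for designs with a prescribed semiregular group, which says that certain sums over orbit representatives are the only obstructions.

## 1. Introduction

Fix $k>t\ge 2$. A *Steiner system* $S(t,k,n)$ is a family of $k$-subsets (*blocks*) of an $n$-set that covers every $t$-subset exactly once. It can exist only if $n$ is *admissible*, meaning that $\binom{k-i}{t-i}$ divides $\binom{n-i}{t-i}$ for $0\le i<t$. A system on $\mathbb Z_n$ is *cyclic* if it is translation invariant, and *strictly cyclic* if in addition every block orbit has length $n$. A system is *rotational* if some automorphism fixes one point and permutes the others in a single cycle.

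### Previous results

Keevash [8] proved that Steiner systems exist for all large admissible $n$. Other proofs are in [3, 5, 9]. None of them provides automorphisms. The following is known when a group is prescribed.

* The orders of cyclic $S(2,k,n)$ were determined for $k=3$ by Peltesohn [13] in 1939, and for $k=4$ by Zhang, Feng and Wang [18] in 2022. For general $k$, Wilson [16] treated large primes $n\equiv1\pmod{k(k-1)}$. To our knowledge, the large orders had not been determined for any $k\ge5$.
* Liu and Feng [10] recently constructed cyclic $S(3,4,n)$ when $n\equiv2,4,10,20\pmod{24}$ and all odd prime factors of $n$ are $1\bmod4$. These orders have density zero. They note that the cyclic and strictly cyclic problems are unresolved even within a fixed admissible congruence class.
* For general $t,k$ and semiregular groups, Chee [1] obtained invariant packings covering all but $o(n^t)$ of the $t$-sets. He records the existence of exact systems as open.

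### New results

Mendis and Wanless [11] study Latin squares with a prescribed symmetry by a method with three parts. They isolate the short orbits. They construct the object from one representative of each orbit (a *contour*, following [15]). They also prove non-existence by summing an invariant over orbit representatives [11, Theorem 5.2]. We state our criterion for Steiner systems in terms of similar sums, and show that once the short orbits are removed, such sums are the only obstructions.

Let $G$ act semiregularly on an $n$-set $V$. An *edge* is a $t$-set, and it is *free* if its stabiliser is trivial. Let $H$ be a $G$-invariant set of free edges. A *strict decomposition* of $H$ is a family of *base blocks* $q$ such that the $k$-sets $gq$, indexed by the pairs $(g,q)$, cover each edge of $H$ once and cover no other edge.

A *test function* is a $G$-invariant map $\psi:\binom Vt\to\mathbb Q/\mathbb Z$ whose sum over the edges of every $k$-set is zero. Call $H$ *balanced* if every test function sums to zero over a set of orbit representatives of $H$.

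**Theorem 1.** *There are $\varepsilon>0$ and $n_0$, depending only on $k,t$, with the following property. Let $G$ act semiregularly on a set of $n\ge n_0$ points. If $t=2$, assume that each element of $G$ has at most $\varepsilon n$ square roots. Let $H$ be a $G$-invariant set of free edges in which every $(t-1)$-set lies in at least $(1-\varepsilon)n$ edges. Then $H$ has a strict decomposition if and only if it is balanced.*

Put $N=\operatorname{lcm}_{0\le i<t}\binom{k-i}{t-i}$.

**Theorem 2.** *Let $n$ be sufficiently large in terms of $k,t$.*

*(a) If $n\equiv t-1\pmod{(t-1)\,k!}$, there is a strictly cyclic $S(t,k,n)$.*

*(b) If $n$ is admissible, every semiregular group on $n$ points of order coprime to $tN$ preserves some $S(t,k,n)$ and acts semiregularly on its blocks. In particular, every large group of order $1\bmod k(k-1)$ has a difference family with block size $k$ and index $1$.*

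**Theorem 3.** *Let $n$ be sufficiently large in terms of $k$.*

*(a) A cyclic $S(2,k,n)$ exists if and only if $n\equiv1$ or $k\pmod{k(k-1)}$.*

*(b) A cyclic $S(3,k,n)$ exists if and only if $n$ is admissible, $\gcd(n,3)\mid k$, and $k$ divides $n$ or $(n-1)(n-2)$. A strictly cyclic one exists if and only if $n$ is admissible, $3\nmid n$, and $k(k-1)(k-2)\mid(n-1)(n-2)$.*

*(c) Cyclic $S(3,4,n)$ and rotational $S(3,4,n)$ each exist if and only if $n\equiv2,4\pmod6$. A strictly cyclic $S(3,4,n)$ exists if and only if $n\equiv2,10\pmod{24}$.*

We do not treat small orders. For $t\ge4$ we evaluate the balance condition only in the cases of Theorem 2.

### Method

We follow the scheme of [3, 9]: reserve, absorber, regularity boost [5], nibble, cover. The main difficulty is to find a sparse set of blocks that generates every possible leftover over $\mathbb Z$. Keevash [9], following Keevash, Sah and Sawhney, generates most blocks by a saturation argument and reaches the rest by randomly permuting the points. Such permutations do not respect $G$. We keep the saturation argument and replace the permutations by a random signed subdivision, modelled on the chromatic subdivision [7].

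## 2. Notation and tools

Implicit constants depend only on $k,t$. We take $\varepsilon$ small and then $n$ large. In Sections 2–5, $G$ satisfies the hypotheses of Theorem 1. We write $J+z$ for $J\cup\{z\}$.

Let $E$ be the free abelian group on the edges and $\bar E$ the free abelian group on their orbits, with projection $y\mapsto\bar y$. Write $\partial_jB$ for the formal sum of the $j$-subsets of $B$, and $\partial=\partial_t$. Let $\Lambda\le\bar E$ be generated by the $\overline{\partial q}$ with $|q|=k$. For invariant $H$, let $[H]\in\bar E$ be the sum of its orbits. Test functions are the characters of $\bar E/\Lambda$, so
$$H\text{ is balanced}\iff[H]\in\Lambda .$$
A strict decomposition expresses $[H]$ as $\sum\overline{\partial q}$. This proves necessity in Theorem 1.

Call $y\in E$ *divisible* if $\binom{k-|I|}{t-|I|}$ divides $\deg_y(I)=\sum_{e\supseteq I}y_e$ whenever $|I|<t$. We use four known results.

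**(T1)** [6, 17] For $k>t\ge0$, on a set of at least $k+t$ points, the divisible vectors are exactly the integer combinations of the $\partial q$. In particular, $N\bar E\subseteq\Lambda$.

**(T2)** [5]; see [2, Theorem 1.2]. Every divisible $t$-graph $S$ has an *absorber*. This is a $t$-graph $A_S$ with no edge inside $V(S)$ such that both $A_S$ and $A_S\cup S$ decompose into complete $t$-graphs on $k$ points.

**(T3)** [12] For every $m\ge1$ there is a bipartite graph with classes $X$ and $Y\sqcup Z$, where $|X|=3m$ and $|Y|=|Z|=2m$, in which $X$ has a perfect matching to $Y\cup Z'$ for every $m$-set $Z'\subseteq Z$. Its maximum degree is at most an absolute constant. (For bounded $m$, take a complete bipartite graph.)

**(T4)** [4] Let $r\ge2$, $\delta\in(0,1)$, $\zeta=\delta/(50r^2)$, and let $\Delta$ be large. Take an $r$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1-\delta}$, and at most $\exp(\Delta^{\zeta^2})$ hyperedges. Take at most $\exp(\Delta^{\zeta^2})$ nonnegative weight functions $w$ on the hyperedges, each with total $w_{\rm tot}\ge\Delta^{1+\delta}\max w$. Then some matching has weight $(1\pm\Delta^{-\zeta})w_{\rm tot}/\Delta$ for each $w$.

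"Whp" means with probability $1-n^{-\omega(1)}$, so we may take union bounds over polynomially many events. The Chernoff and bounded differences inequalities give the following.

**(P1)** A sum of independent variables in $[0,O(1)]$ with mean at most $\mu$ is whp $O(\mu+\log^2n)$.

**(P2)** Suppose that each of at most $n$ events depends on $O(1)$ members of a family of independent variables, and each variable affects $O(1)$ events. Then whp the number of events that occur is within $n^{2/3}$ of its mean.

For a list $\mathcal X$ of sets, the *load* $\ell_{\mathcal X}(J)$ is the number of pairs $(g,X)\in G\times\mathcal X$ with $J\subseteq gX$. Loads are $G$-invariant. By semiregularity, one set $X$ contributes at most $|X|$ to the load of a nonempty set. In particular, any orbit contains only $O(1)$ edges through a given $(t-1)$-set.

We regard a list of vectors $y\in E$ as a list of edges with multiplicities $|y_e|$. Such a list is *$\theta$-sparse* if every $(t-1)$-set has load at most $\theta n$. This implies $\ell(J)\le\theta n^{t-|J|}$ for all $|J|<t$. A $t$-graph is *$\theta$-bounded* if each $(t-1)$-set lies in at most $\theta n$ of its edges.

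A point $z\notin X$ is *generic* for $X$ if the edges $J+z$, for $J\in\binom X{t-1}$, lie in distinct orbits, none of which contains an edge inside $X$. If these edges also lie in $H$, then $z$ is an *$H$-extension* of $X$.

**Lemma 4.** *If $|X|=O(1)$, all but $O(\varepsilon n)$ points are generic for $X$. Hence, if all $(t-1)$-degrees of $H$ are at least $(1-2\varepsilon)n$, then $X$ has $(1-O(\varepsilon))n$ $H$-extensions.*

*Proof.* If $z\notin X$ is not generic, then $g(J+z)\subseteq X+z$ for some $J$ and some $g\ne1$. Thus $gz\in X$. At most $|X|^2$ elements $g$ send a point of $X$ into $X$, and these account for $O(1)$ points $z$. Otherwise $gJ\subseteq\{z\}$. Then $t=2$, $J=\{a\}$, $z=ga$ and $g^2a\in X$. The hypothesis on square roots leaves at most $|X|^2\varepsilon n$ such points. ∎

## 3. A sparse generating set

A list $\mathcal Y$ of vectors *spans* $x\in\bar E$ if $x\in\langle\bar y:y\in\mathcal Y\rangle+N\bar E$.

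**Proposition 5.** *For each $\rho\in(0,1)$ there is $\gamma\in(0,\rho]$ such that the following holds for large $n$. Let $R$ be an invariant $n^{-\rho}$-bounded set of free edges. Then there is a list $\mathcal Q$ of $k$-sets such that $(\partial q)_{q\in\mathcal Q}$ is $n^{-\gamma}$-sparse and spans every $x\in\Lambda$ supported on the orbits of $R$.*

We need one lemma that does not involve the group.

**Lemma 6.** *Let $k\ge a>b\ge1$ and $|W|\le n$. There is a list $\mathcal B$ of $a$-subsets of $W$, covering each $b$-set $O(\log^2n)$ times, such that the vectors $\partial_bB$ with $B\in\mathcal B$ generate all $\partial_bB$ with $B\in\binom Wa$, modulo $N$.*

*Proof.* We may assume $|W|\ge a$. Put $m=\binom{|W|}b$ and sample $a$-sets independently and uniformly. The subgroup of $(\mathbb Z/N)^m$ that they generate increases at most $m\log_2N$ times. The probability of an increase at step $j+1$ is nonincreasing in $j$, so it is at most $1/2$ for $j=\lceil2m\log_2N\rceil$. By symmetry, any given $\partial_bB$ is generated by $j$ samples with probability at least $1/2$. Take $\lceil\log^2n\rceil$ independent batches of $j$ samples, and apply a union bound and (P1). ∎

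For an injection $c:I\to V\setminus I$, define the *octahedron*
$$\Pi(I,c)=\sum_{J\subseteq I}(-1)^{|I\setminus J|}\,\bigl(J\cup c(I\setminus J)\bigr).$$
The sets in this sum are its *faces*. The face $I$ is the *base* and the others are *proper*. If $B$ is disjoint from $I\cup c(I)$, then
$$\sum_{J\subseteq I}(-1)^{|I\setminus J|}\,\partial\bigl(J\cup c(I\setminus J)\cup B\bigr)=\Pi(I,c)*\partial_{t-|I|}B.\tag{1}$$
Here $*$ is the bilinear extension of union, and the right side is zero if $|I|>t$. Indeed, an edge missing both $u$ and $c(u)$ cancels when we toggle the membership of $u$ in $J$. In particular, the right side is divisible when $|I|+|B|=k$, and octahedra based on edges are divisible.

*Proof of Proposition 5.* Call $y\in E$ *small* if it is divisible and $\sum|y_e|=O(1)$. Steps 1–5 produce a sparse spanning list of small vectors. Step 6 converts them into blocks.

**Step 1: moving every edge into a few orbits.** Put $p=n^{-2^{-t-1}}$. Form $K$ by selecting each edge orbit independently with probability $p$. Edge stabilisers have order at most $t$, so whp $|K|=O(pn^t/|G|)$. A *$K$-octahedron* is an octahedron based on an edge whose $m=2^t-1$ proper faces lie in distinct orbits, all belonging to $K$.

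Choose the $2t$ points of a $K$-octahedron one at a time, in any fixed order. By Lemma 4 and (P2), whp a point that completes $s$ proper faces has $\Theta(p^sn)$ valid values, for every valid choice of the earlier points. Here $s\le2^{t-1}$, so $p^sn\ge n^{3/4}$. Fix such a $K$. Each edge is then the base of $\Omega(p^mn^t)$ $K$-octahedra, and each $(t-1)$-set lies in a face of $O(p^mn^{t+1})$ of them.

For one representative $e$ of each edge orbit, independently choose a uniformly random $K$-octahedron $o_e$ with base $e$. The two counts show that each $(t-1)$-set has expected load $O(n)$. By (P1) we may fix the choices so that
$$\text{the list of these }o_e\text{ is }O(1)\text{-sparse}.\tag{2}$$
For every other edge $e$, let $o_e$ be a translate of the chosen octahedron with base $e$. Then $\pi(\bar e)=\overline{o_e}$ defines an endomorphism of $\bar E$, and the image of $1-\pi$ is supported on $K$.

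**Step 2: generating most blocks.** For a $k$-set $q$, put $y_q=\partial q-\sum_{e\subseteq q}o_e$. This is a small vector with $\overline{y_q}=(1-\pi)\overline{\partial q}$.

Build a list $\mathcal Y_0$ greedily. Call a $(t-1)$-set *saturated* if its current load is at least $\sqrt p\,n$. Add $y_q$ whenever $\overline{y_q}$ is not yet spanned and no face of any $o_e$ with $e\subseteq q$ contains a saturated set. The final list is $2\sqrt p$-sparse.

Each addition enlarges a subgroup of $(\mathbb Z/N)^K$, so there are $O(|K|)$ additions. The total load of all $(t-1)$-sets is therefore $O(|G||K|)=O(pn^t)$, and $O(\sqrt p\,n^{t-1})$ of them are saturated. By (2), only $O(\sqrt p\,n^t)$ edges $e$ have a saturated set in a face of $o_e$. Call $q$ *good* if $\mathcal Y_0$ spans $(1-\pi)\overline{\partial q}$. Goodness is $G$-invariant, and all but an $O(\sqrt p)$ proportion of the $k$-sets are good.

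For $|S|\le k$, let $b(S)$ be the proportion of $k$-sets containing $S$ that are not good. Define
$$\Gamma=\{S:\ |S|\le k,\ \ b(S')<(\log n)^{|S'|-k}\text{ for all }S'\subseteq S\}.$$
This family is invariant and contains $\emptyset$, and its $k$-sets are good. Since $b(S')$ is the average of $b(S'+z)$ over $z\notin S'$, Markov's inequality gives
$$S\in\Gamma,\ |S|<k\ \Longrightarrow\ S+z\in\Gamma\text{ for all but }O(n/\log n)\text{ points }z.\tag{3}$$

**Step 3: a random subdivision.** Choose a representative of every orbit of nonempty sets of size at most $k$. For each representative $I$ we shall choose an injection $c_I:I\to V\setminus I$ and a set $W_I\subseteq V\setminus(I\cup c_I(I))$. We call $(gc_Ig^{-1},gW_I)$ a *frame* of $gI$. Each set has at most $k$ frames.

Let $W^*(I)$ be the intersection of the sets $W$ over all frames $(c,W)$ of all nonempty subsets of $I$, with $W^*(\emptyset)=V$. Define $\mathcal S(\emptyset)=\{\emptyset\}$ and
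$$\mathcal S(I)=\{S\cup c(I\setminus J):\ (c,W)\text{ a frame of }I,\ J\subsetneq I,\ S\in\mathcal S(J)\}.$$
Both definitions commute with $G$, and $|\mathcal S(I)|=O(1)$. We require two conditions.

* (C1) $c_I(I)\subseteq W^*(J)$ for every $J\subsetneq I$.
* (C2) Every member of $\mathcal S(I)$ is an $|I|$-set in $\Gamma$.

Put $h=k2^k$ and $M=4th$. Let $p_i=n^{-\rho M^{i-t}}$ for $0\le i\le t$, and let $\sigma_i=p_{\min(i,t)-1}^{\,h}$ for $1\le i\le k$. Then
$$p_t=n^{-\rho},\qquad \sigma_i\ge n^{-1/4},\qquad \sigma_i^t=p_i^{1/4}\quad(i\le t).$$
For representatives $I$ with $|I|<t$ and for $z\in V$, take independent Bernoulli variables $\xi(I,z)$ of mean $p_{|I|}$. Once $c_I$ is chosen, let $W_I$ consist of the points $z\notin I\cup c_I(I)$ with $\xi(I,z)=1$. For $|I|\ge t$, let $W_I=V\setminus(I\cup c_I(I))$.

Choose the maps $c_I$ in increasing order of $i=|I|$, independently for different representatives of the same size. Choose the values of $c_I$ one at a time. Each value is uniform among the unused points outside $I$ that satisfy (C1) and that extend, within $\Gamma$, each partly constructed set $S\cup c_I(I\setminus J)$ to which the value will belong.

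By (3), the conditions involving $\Gamma$ exclude $o(n)$ points. Apart from $O(1)$ further exclusions, (C1) asks that fewer than $h$ variables $\xi(J_0,g^{-1}z)$, with $|J_0|<\min(i,t)$, equal $1$. Apply (P2), with a union bound over $I$ and over all families of $O(1)$ members of $\Gamma$ of size less than $k$. Whp there are always at least $\sigma_in$ choices. The event that guarantees this depends only on the $\xi(J_0,\cdot)$ with $|J_0|<i$, and we abort if it fails.

Thus, given the earlier levels, any $j$ specified values of $c_I$ are attained with probability at most $(\sigma_in)^{-j}$. Also, the variables $\xi$ of level $i$ are independent of the maps $c_I$ of level $i$. Write $\Pi_I=\Pi(I,c_I)$.

**Step 4: rewriting a lattice vector.** Call a pair $(I,B)$ *ready* if $|I|+|B|=k$, $B\subseteq W^*(I)$, and $S\cup B$ is a $k$-set in $\Gamma$ for every $S\in\mathcal S(I)$. Readiness is $G$-invariant. The definitions and (C1), (C2) give three facts.

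* If $|I|=k$, then $(I,\emptyset)$ is ready.
* If $(I,B)$ is ready, $I$ is a representative and $J\subsetneq I$, then $(J,\,c_I(I\setminus J)\cup B)$ is ready.
* If $(\emptyset,B)$ is ready, then $B$ is good.

Let $x\in\Lambda$ be supported on $R$. Write $x=\sum_ja_j\overline{\partial(I_j\cup B_j)}$ with $|I_j|=k$ and $B_j=\emptyset$. For $i=k,k-1,\dots,1$, translate each pair $(I,B)$ with $|I|=i$ so that $I$ is a representative, and replace it by the formal combination
$$-\sum_{J\subsetneq I}(-1)^{|I\setminus J|}\,\bigl(J,\ c_I(I\setminus J)\cup B\bigr).$$
By (1), each replacement leaves a remainder $\overline{\Pi_I*\partial_{t-i}B}$, multiplied by the coefficient of the pair.

For $i>t$ the remainder is zero. These replacements also preserve the second identity $x=\sum_ja_j\overline{\partial I_j}$, because $\sum_{J\subseteq I}(-1)^{|I\setminus J|}\partial J=0$ when $|I|>t$. So when we reach $i=t$, the pairs whose first entry lies in the orbit of an edge $e$ have total coefficient $x_{\bar e}$. At the end we obtain
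$$x=\sum_{e\in R}x_{\bar e}\,\overline{\Pi_e}+\sum_{1\le|I|<t}\overline{\Pi_I*y_I}+x'.\tag{4}$$
Both sums run over representatives. Each $y_I$ is an integer combination of vectors $\partial_{t-|I|}B$ with $B\in\binom{W_I}{k-|I|}$. The vector $x'$ is an integer combination of vectors $\overline{\partial q}$ with $q$ good.

Let $R'$ be the list consisting of:

* the proper faces of $\Pi_e$, for representatives $e\in R$;
* the edges $P\cup f$, where $I$ is a representative with $1\le|I|<t$, $P$ is a face of $\Pi_I$, and $f\in\binom{W_I}{t-|I|}$.

By (4), $x'$ is supported on the orbits of members of $R'$. Let $\mathcal B_I$ be given by Lemma 6 for $W_I$, with $a=k-|I|$ and $b=t-|I|$. Let $\mathcal Y$ be the following list of small vectors:
$$\mathcal Y_0;\qquad \Pi_e\ \ (e\in R\text{ a representative});\qquad \Pi_I*\partial_{t-|I|}B\ \ (B\in\mathcal B_I);\qquad o_e\ \ (e\in R').$$
The first part spans $(1-\pi)x'$, and the last part spans $\pi x'$. The middle parts span the two sums in (4). So $\mathcal Y$ spans $x$, and $\mathcal Y$ does not depend on $x$.

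**Step 5: sparsity.** Fix a $(t-1)$-set $J_1$. Let $\mathcal T$ be the set of orbits $\bar e$ for which some translate of $o_e$ has a face containing $J_1$. By (2), $|\mathcal T|=O(n)$. This set was determined before Step 3. We claim that whp
$$O(p_1^{1/2}n)\text{ entries of }R'\text{ have their orbit in }\mathcal T.\tag{5}$$

First consider the proper faces of the $\Pi_e$. Fix an edge $P$. For each $J\subsetneq P$, at most $p_tn^{t-|J|}$ edges $ge\in R$ satisfy $ge\cap P=J$. For each of them, $P$ is a face of $g\Pi_e$ with probability $O((\sigma_tn)^{-(t-|J|)})$. So the orbit of $P$ receives $O(p_t\sigma_t^{-t})=O(p_t^{3/4})$ entries in expectation. By (P1), whp $\mathcal T$ receives $O(p_t^{3/4}n)$ entries.

Now fix $1\le i<t$. Apply the same calculation with all $i$-sets in place of $R$, this time allowing $J=P$. Whp each orbit of $i$-sets contains $O(\sigma_i^{-t})=O(p_i^{-1/4})$ faces of the $\Pi_I$, counted with multiplicity. Condition on this.

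Consider the triples $(I,P,f)$ in which $|I|=i$, $P$ is a face of $\Pi_I$, $|f|=t-i$, and $P\cup f$ is an edge with orbit in $\mathcal T$. There are $m'=O(p_i^{-1/4}n)$ of them. To see this, choose the representative edge of the orbit, then its subset corresponding to $P$, then $(I,P)$, and finally one of at most $i$ translations.

A triple gives an entry of $R'$ only if $\xi(I,z)=1$ for all $z\in f$. Call such a triple *successful*. Fix a positive integer $s$, and put $\mu=p_i^{1/2}n$. Only $O_s(1)$ triples have all their variables in a given set of at most $st$ variables. Hence, if at least $\mu$ triples are successful, there are at least $(\mu/2)^s$ sequences of $s$ successful triples in which each term uses a new variable. The expected number of such sequences is at most $(p_im')^s$. So this event has probability at most
$$(2p_im'/\mu)^s=O_s(p_i^{s/4}).$$
Since $s$ is arbitrary, (5) follows.

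Fix an outcome in which (5) holds for every $J_1$. Then $(o_e)_{e\in R'}$ is $O(p_1^{1/2})$-sparse. So is $R'$, because $e$ is a face of $o_e$. The middle parts of $\mathcal Y$ use each representative of $R$ once and each entry of $R'$ at most $O(\log^2n)$ times. Therefore $\mathcal Y$ is $\theta$-sparse with $\theta=n^{-2\gamma}$, for some $\gamma=\gamma(k,t,\rho)\in(0,\rho/2]$.

**Step 6: conversion to blocks.** Let $y$ be small, and let $Z$ be a $(k+t)$-set disjoint from its edges. We claim that $y$ is an integer combination of vectors $\partial q$, each with $q\subseteq e\cup Z$ for some edge $e$ of $y$.

We subtract such vectors successively. The residual stays divisible, and for each of its edges $f$, the set $f\setminus Z$ stays inside an edge of $y$. Choose a residual edge $f$ with $I=f\setminus Z$ as large as possible. All residual edges containing $I$ lie in $I\cup Z$. Deleting $I$ from them gives a vector on $Z$ that is divisible for the parameters $(k-|I|,t-|I|)$. By (T1), it equals $\sum a_B\partial_{t-|I|}B$ with $B\in\binom Z{k-|I|}$. Subtract $\sum a_B\partial(I\cup B)$. This removes all edges with $f\setminus Z=I$, and otherwise changes only edges with $f\setminus Z\subsetneq I$. The process terminates, which proves the claim.

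For each $y\in\mathcal Y$, choose such a set $Z_y$ uniformly and independently. Let $\mathcal Q$ list all $k$-subsets of the sets $e\cup Z_y$, where $e$ is an edge of $y$. The expected load of a $(t-1)$-set $J$ is
$$\sum_{J'\subseteq J}O\bigl(\ell_{\mathcal Y}(J')\,n^{-|J\setminus J'|}\bigr)=O(\theta n).$$
An application of (P1) completes the proof. ∎

## 4. The absorber

We build the absorber on additional points and then map those points into $V$.

**Lemma 7.** *For every $C\ge1$ there is $C'$ with the following property. Let $G$ act semiregularly on a finite set $U$ disjoint from $V$. Let $F$ be an invariant $t$-graph on $V\cup U$ such that:*

1. *every edge meets $U$, and meets each orbit of $U$ at most once;*
2. *every point of $U$ lies in at most $C$ edges;*
3. *every $J\subseteq V$ with $|J|<t$ lies in at most $\theta n^{t-|J|}$ edges.*

*Let $H_0$ be an invariant set of free edges on $V$ such that every set of at most $(tC)^2$ points has at least $pn$ $H_0$-extensions. Put $D=C'/p$, and suppose $1/n\le\theta\le D^{-t}$. Then some equivariant map $\phi:V\cup U\to V$, fixing $V$ pointwise, sends the edges of $F$ injectively to edges of $H_0$, with $2D^t\theta$-bounded image.*

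*Proof.* Take $C'=t\,2^{(tC)^2+2}$. We define $\phi$ on one orbit of $U$ at a time. Let $d(J)$ count the edges of $F$ whose already mapped part has image containing $J$. Call a $j$-set with $1\le j<t$ *full* if $d(J)\ge D^j\theta n^{t-j}$, and call a $t$-set *full* if $d(J)\ge1$. We maintain $d(J)\le2D^{|J|}\theta n^{t-|J|}$ for $|J|<t$.

For $w\in U$, let $B_w$ be the union of the edges through $w$. To map the orbit of $u$, let $X$ be the image of the already mapped points of $\bigcup_{w\in B_u\cap U}B_w$. Then $|X|\le(tC)^2$. Choose an $H_0$-extension $z$ of $X$ such that no $J+z$ with $J\subseteq X$ and $|J|<t$ is full. Since $\sum_{z\notin J}d(J+z)\le t\,d(J)$, each $J$ excludes at most $2tn/D$ points. For $|J|=t-1$ this uses $\theta\le D^{-t}$. At most $pn/2$ points are excluded in total, so $z$ exists. Set $\phi(gu)=gz$.

The map stays injective on every $B_w$. For two points of one orbit this follows from semiregularity, and otherwise it follows from $z\notin X$. Each newly completed orbit of edges has exactly one member through $u$. These members map to edges $J+z$ in distinct, previously unused, free orbits of $H_0$. Finally, $d$ increases only on sets that were not full, and by at most $tC\le D$. Since $\theta n\ge1$, the bound on $d$ is maintained. ∎

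Since $t\ge2$, the map $\phi$ is injective on any $k$-set all of whose edges lie in $F\cup\binom Vt$. So it carries blocks to blocks.

**Proposition 8.** *Let $H$ be as in Theorem 1, and let $R\subseteq H$ and $\gamma$ be as in Proposition 5. There is an invariant $O(n^{-\gamma})$-bounded $A\subseteq H\setminus R$ such that $A\cup L$ has a strict decomposition for every invariant balanced $L\subseteq R$.*

*Proof.* Take $\mathcal Q$ from Proposition 5. For each edge orbit $\omega$, fix a representative $e_\omega$, and let $m_\omega$ be the coefficient of $\omega$ in $[R]+\sum_{q\in\mathcal Q}\overline{\partial q}$. Let $\mathcal Z$ list $N$ copies of each $\partial q$ with $q\in\mathcal Q$, and $m_\omega$ copies of each $Ne_\omega$. This list is $O(n^{-\gamma})$-sparse.

For balanced $L\subseteq R$, we can write $[L]=\sum a_q\overline{\partial q}+N\sum b_\omega\omega$ with $0\le a_q<N$. This forces $|b_\omega|\le m_\omega$. Hence
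$$[L]=\sum_{y\in\mathcal Z}c_y\bar y\qquad\text{with all }c_y\in\{-1,0,1\}.\tag{6}$$

We now construct $F$. Each new point belongs to a new regular $G$-orbit, and each graph is added together with all its translates.

A *token at $e$* is a graph $\binom{e\cup T}t\setminus\{e\}$, where $T$ consists of $k-t$ new points. Its *type* is the orbit of $e$. A *bundle* is a union of tokens from distinct token orbits. It consists either of one token at each edge of a $k$-set $q$, or of $N$ tokens at one edge $e$. A bundle is divisible, being a sum of complete graphs on $k$ points minus $\partial q$ or $Ne$. There are only two isomorphism types of bundle, so (T2) supplies absorbers of size $O(1)$.

Let $d_\omega$ be the coefficient of $\omega$ in $\sum_{y\in\mathcal Z}\bar y$. It is positive for every orbit of $R$. The construction has three stages.

1. For each $y\in\mathcal Z$, create two bundles, each with a new token at every edge of $y$, counted with multiplicity. For each $\omega$ with $d_\omega>0$, also create one *spare* token at $e_\omega$. This gives $2d_\omega+1$ token orbits of type $\omega$.
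2. For each such $\omega$, take the graph of (T3) with $m=d_\omega+1$. Delete one vertex of $Z$, and label the other vertices of $Z$ by these $2d_\omega+1$ tokens, translated to lie at $e_\omega$. Give each vertex of $Y$ one new token at $e_\omega$, and each vertex of $X$ a set of $N-1$ new tokens at $e_\omega$. For each edge of this bipartite graph, the tokens at its two ends form a bundle.
3. Attach an absorber $A_S$ to each bundle $S$ from stages 1 and 2, using new points outside $V(S)$.

Let $F$ be the union of all tokens and absorbers and their translates. These graphs are edge-disjoint. Each token orbit is represented in $O(1)$ bundles, so conditions 1 and 2 of Lemma 7 hold with $C=O(1)$. A set $J\subseteq V$ with $|J|<t$ has degree $O(\ell_{\mathcal Z}(J))$ in $F$, so condition 3 holds with $\theta=O(n^{-\gamma})$. By Lemma 4 we may apply Lemma 7 with $H_0=H\setminus R$ and $p=1/2$. Put $A=\phi(F)$. It remains to decompose $F\cup L$.

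Using (6), *activate* $1-c_y$ of the two bundles of each $y$. For each orbit $\omega$ of $L$, combine the spare token with $e_\omega$ to form a base block. The number of tokens of type $\omega$ used so far is
$$\sum_y(1-c_y)\bar y_\omega+[L]_\omega=d_\omega .$$
So exactly $d_\omega+1$ of the tokens labelling $Z$ remain. Match them and $Y$ to $X$ by (T3), and activate the bundles of this matching. Every token orbit has now been used exactly once.

Decompose $A_S\cup S$ for each active bundle $S$, and decompose $A_S$ for each inactive one. Together with the blocks through $L$, this gives base blocks for $F\cup L$. Their images under $\phi$ form a strict decomposition of $A\cup L$. ∎

## 5. Proof of Theorem 1

**Lemma 9.** *There is $\eta=\eta(k,t)\in(0,1)$ with the following property. Let $H'$ be an invariant set of free edges with all $(t-1)$-degrees at least $(1-2\varepsilon)n$. Then $H'\setminus L_1$ has a strict decomposition for some invariant $n^{-\eta}$-bounded $L_1\subseteq H'$.*

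*Proof.* We combine the boost of [5] with the orbit hypergraph used in [1]. Call a set a *clique* if its edges lie in $H'$ and in distinct orbits. By Lemma 4, each $e\in H'$ lies in $(1-O(\varepsilon))\binom nj$ cliques of size $t+j$, for $j\le k$. Put $D=\binom n{k-t}$, and let $D-\delta_e$ be the number of $k$-cliques through $e$. Then $\delta_e=O(\varepsilon n^{k-t})$.

For every $(k+t)$-clique $Z\supseteq e$, apply (T1) to $Ne$. This gives rational numbers $\beta_{e,Z}(q)=O(1)$, supported on the $k$-subsets of $Z$, with $\sum_q\beta_{e,Z}(q)\,\partial q=e$. Let $\beta_e$ be their average over the $\Theta(n^k)$ choices of $Z$. Give each $k$-clique the weight
$$w(q)=1+\sum_e\delta_e\beta_e(q).$$
The weights through each edge of $H'$ sum to $D$. Each $q$ lies in $O(n^t)$ sets $Z$, so $w(q)=1+O(\varepsilon)$. After averaging over $G$, we may assume that $w$ is invariant.

Retain each orbit of $k$-cliques independently with probability $w/2$. Form a hypergraph on the orbits of $H'$, with one hyperedge for each retained orbit. The hyperedge consists of the $\binom kt$ corresponding edge orbits and one private extra vertex, which prevents repeated hyperedges.

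The clique orbits that cover $\bar e$ correspond bijectively to the cliques through $e$. By Chernoff's inequality, we may therefore assume that every $\bar e$ has degree $D/2\pm D^{2/3}$.

The codegree of distinct orbits $\bar e,\bar f$ is at most the number of $k$-sets containing $e$ and some $gf$. The $O(1)$ translates $gf$ that meet $e$ contribute $O(n^{k-t-1})$. The others contribute $O(n\cdot n^{k-2t})=O(n^{k-t-1})$.

Apply (T4) with $\Delta=D/2+D^{2/3}$ and $\delta=1/(2k)$. For each $(t-1)$-set $J$, weight a hyperedge by the number of edges through $J$ whose orbits it contains. These weights are $O(1)$, and their total is $(1-O(n^{-1/3}))\Delta\deg_{H'}(J)$. The resulting matching gives base blocks that cover all but $O(n\Delta^{-\zeta}+n^{2/3})$ of the edges through each $J$. ∎

*Proof of Theorem 1.* Let $H$ be balanced. Put $C=\binom kt$, and choose $\rho>0$ sufficiently small in terms of $k,t,\eta$.

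Form $R$ by selecting each orbit of $H$ independently with probability $n^{-\rho}/2$. By Lemma 4 and (P2), we may fix $R$ so that it is $n^{-\rho}$-bounded and every set of at most $(tC)^2$ points has at least $n^{1-O(\rho)}$ $R$-extensions.

Take $A$ from Proposition 8. The case $L=\emptyset$ shows that $A$ is balanced. Apply Lemma 9 to $H'=H\setminus(R\cup A)$, obtaining base blocks and a leftover $L_1$.

Attach one token to a representative of each orbit of $L_1$, together with its translates. Map these tokens into $R$ by Lemma 7, with $\theta=O(n^{-\eta})$ and $p=n^{-O(\rho)}$. The hypothesis on $\theta$ holds by the choice of $\rho$. Each token, together with its edge, gives a further base block.

The edges still uncovered form $A\cup L$ for some invariant $L\subseteq R$. Now $[L]$ equals $[H]-[A]$ minus a sum of vectors $\overline{\partial q}$, so $L$ is balanced. Proposition 8 decomposes $A\cup L$. ∎

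## 6. Evaluating the obstructions

In a cyclic group or a group of odd order, each element has at most two square roots. So the extra hypothesis for $t=2$ holds throughout this section.

### Proof of Theorem 2

Let $H=\binom Vt$. In both parts $|G|$ is coprime to $t$, so all edges are free. It suffices to show that $[H]\in\Lambda$.

(b) By (T1), admissibility gives $|G|[H]\in\Lambda$. Also $N[H]\in\Lambda$, and $\gcd(|G|,N)=1$.

(a) Put $d=t-1$, so that $n/d\equiv1\pmod{k!}$. Split $\mathbb Z_n$ into consecutive intervals $V_1,\dots,V_d$ of length $n/d$. The subgroup $P$ of order $d$ permutes them cyclically. To a set $S$ associate the sequence $(|S\cap V_j|-1)_{j=1}^d$.

For an edge, this sequence has sum $1$. By the cycle lemma [14], exactly one of its cyclic shifts has all partial sums positive. Let $a\in E$ be the sum of the edges whose own sequence has all partial sums positive. Then $a$ contains one edge from each $P$-orbit, so $\bar a=(n/d)[H]$.

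We show that $a$ is divisible. The sequence of a $(t-1)$-set $J$ has sum $0$. If it has a negative partial sum, then $\deg_a(J)=0$. Otherwise, let $j\ge1$ be the first index at which the partial sum is $0$. An edge $J+z$ occurs in $a$ exactly when $z\in V_1\cup\dots\cup V_j$. This union contains $j$ points of $J$, so
$$\deg_a(J)=j(n/d-1)\equiv0\pmod{k!}.$$
For $|I|=i<t$, the number $(t-i)\deg_a(I)$ is the sum of $\deg_a(J)$ over the $(t-1)$-sets $J\supseteq I$. Since $(t-i)\binom{k-i}{t-i}$ divides $k!$, the vector $a$ is divisible.

By (T1), $(n/d)[H]\in\Lambda$. Since $n/d\equiv1\pmod N$, it follows that $[H]\in\Lambda$. ∎

### Test functions for $t=2$ and $t=3$

Now let $G=V=\mathbb Z_n$, and write $\bar E_t,\Lambda_t$ to indicate $t$. The operator $\partial_2$ induces a map $\operatorname{sh}:\bar E_3\to\bar E_2$, and $\operatorname{sh}(\Lambda_3)=(k-2)\Lambda_2$. If $3\mid n$, let $s:\bar E_3\to\mathbb Z/3$ send the orbit of a triple to the sum of its points.

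**Lemma 10.** *(a) Suppose that the coefficient sum of $y\in\bar E_2$ is divisible by $\binom k2$. If $n$ is even and $k$ is odd, suppose also that its coefficients on odd differences have even sum. Then $y\in\Lambda_2$.*

*(b) Suppose that $x\in\bar E_3$ satisfies $\operatorname{sh}(x)\in(k-2)\Lambda_2$. If $3\mid n$ and $3\nmid k$, suppose also that $s(x)=0$. Then $x\in\Lambda_3$.*

*Proof.* By (T1), the degrees modulo the numbers $\binom{k-i}{t-i}$ embed $E/\langle\partial q\rangle$ in a finite abelian group. Characters extend to that group. So any function $\psi$ into $\mathbb Q/\mathbb Z$ that sums to zero on every $k$-set, invariant or not, has the form
$$\psi(e)=\sum_{I\subsetneq e}h(I),\qquad\text{where }\tbinom{k-|I|}{t-|I|}h(I)=0.\tag{7}$$

(a) A test function has the form $\psi(uv)=h(u)+h(v)+c$, with $(k-1)h=0$ and $\binom k2c=0$. Put $h'(u)=h(u+1)-h(u)$. Invariance gives $h'(u)+h'(v)=0$ for all $u\ne v$. Thus $h'$ is a constant $a$ with $2a=na=(k-1)a=0$. Hence $\psi(uv)=c'+(u+v)a$ with $\binom k2c'=0$, and $a=0$ unless $n$ is even and $k$ is odd. The hypotheses give $\psi(y)=0$.

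(b) For a function $f$ on pairs, let $\delta f(e)$ be its sum over the pairs in the triple $e$. Let $\psi$ be a test function. By (7) and the divisibility of $\mathbb Q/\mathbb Z$, we have $\psi=\delta f$ for some $f$.

Put $f'(u,v)=f(u+1,v+1)-f(u,v)$. Then $\delta f'=0$. Applying (7) with parameters $(k,t)=(3,2)$ gives
$$f'(u,v)=h(u)+h(v)+c,\qquad 2h=0,\quad 3c=0.$$
Summing over all $n$ translates of a pair gives $nc=0$. In particular, $c=0$ unless $3\mid n$.

We may assume that $\sum_uh(u)=0$. If $n$ is odd, add $1/2$ to $h$ if necessary. If $n$ is even, the equality follows by summing $f'(u,u+n/2)$ over $0\le u<n/2$, since that sum telescopes to zero.

Hence $h(u)=h_1(u+1)-h_1(u)$ for some $h_1$ with $2h_1=0$. The function
$$f_0(u,v)=f(u,v)-h_1(u)-h_1(v)-2c(u+v)$$
is translation invariant, and $\psi=\delta f_0+cs$. (The last term is absent if $3\nmid n$.)

The negative of a pair is a translate of it, so $\psi(e)-\psi(-e)=2cs(e)$. Therefore $cs$ and $\delta f_0$ are both test functions. If $3\mid k$, the sum of $cs$ over a $k$-set $q$ is $c\sum_{u\in q}u$, which forces $c=0$. So $cs(x)=0$ in every case. Finally, choose $x_0\in\Lambda_3$ with $\operatorname{sh}(x_0)=\operatorname{sh}(x)$. Then $\delta f_0(x)=\delta f_0(x_0)=0$. ∎

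### Proof of Theorem 3

**Necessity.** In a cyclic $S(t,k,n)$, suppose that a block $q$ has a stabiliser $S$ of order at least $t$. For $a,b\in q$, the blocks $q$ and $q+b-a$ share $b+S$, so they coincide. Thus $q$ is a coset of $S$, and $k\mid n$.

Let $t=2$. If $k\nmid n$, all block orbits have length $n$, so $k(k-1)\mid n-1$. If $k\mid n$, then $k-1\mid n-1$ gives $n\equiv k\pmod{k(k-1)}$.

Let $t=3$. Each pair lies in $\lambda=(n-2)/(k-2)$ blocks, and each point lies in $r=(n-1)\lambda/(k-1)$ blocks. Note that
$$2r\equiv(k-1)(k-2)r=(n-1)(n-2)\pmod k.\tag{8}$$
If $3\mid n$, the block through $\{0,n/3,2n/3\}$ is fixed by the subgroup of order $3$. So $3\mid k$, and the system is not strictly cyclic. If $k\nmid n$, every block orbit contributes $k$ or $k/2$ to $r$, so $k\mid(n-1)(n-2)$ by (8). In a strictly cyclic system, $k\mid r$. These are the stated conditions.

**Sufficiency in (a).** If $n\equiv1\pmod{k(k-1)}$, let $H$ consist of all pairs. If $n\equiv k$, take the cosets of the subgroup of order $k$ as blocks, and let $H$ consist of the remaining pairs. An even $n$ occurs only in the second case with $k$ even, and then the pairs of difference $n/2$ have been removed. So all edges of $H$ are free.

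The number of orbits of $H$ is $(n-1)/2$ or $(n-k)/2$ respectively, which is a multiple of $\binom k2$. Lemma 10(a) and Theorem 1 finish the proof. We may also prescribe any bounded number of base blocks whose edges lie in distinct orbits of $H$, since removing those orbits preserves balance.

**Sufficiency in (b).** We first construct a cyclic partial system $\mathcal P$ of at most two short orbits. Let $r_{\mathcal P}$ be the number of its blocks through a point. We want $k\mid r-r_{\mathcal P}$. In the strictly cyclic case, take $\mathcal P=\emptyset$.

Otherwise, if $k\mid n$, start with the cosets of the subgroup of order $k$. If $k\nmid n$, start with no blocks. In both cases, (8) gives $2(r-r_{\mathcal P})\equiv0\pmod k$.

Suppose that $r-r_{\mathcal P}\not\equiv0\pmod k$. Then $k$ is even, and so is $n$, because $k-2\mid n-2$. Add the orbit of $Q\cup(Q+n/2)$, where $Q=\{2,4,8,\dots,2^{k/2}\}$. The differences of $Q$ are distinct and $n$ is large, so these blocks meet each other, and any chosen coset, in at most two points. This orbit adds $k/2$ to $r_{\mathcal P}$, as required.

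Let $H$ be the set of triples not covered by $\mathcal P$. Its pair degrees are $n-O(1)$. Non-free triples exist only if $3\mid n$. In that case the hypotheses force $3\mid k$ and $k\mid n$, so the cosets cover them.

Put $y=\operatorname{sh}([H])/(k-2)$. If a pair $I$ lies in $d_{\mathcal P}(I)$ blocks of $\mathcal P$, then its orbit has coefficient
$$\frac{\lambda-d_{\mathcal P}(I)}{|\operatorname{Stab}(I)|}$$
in $y$. The sum of these coefficients is
$$\tfrac12\sum_{u\ne0}\bigl(\lambda-d_{\mathcal P}(\{0,u\})\bigr)=\tfrac12(k-1)(r-r_{\mathcal P}),$$
which is an integer multiple of $\binom k2$. All coefficients other than the one at difference $n/2$ are integers, so that one is an integer too.

If $n$ is even and $k$ is odd, then $\mathcal P$ covers only pairs of even difference. The coefficients on odd differences then sum to $n(n-2)/(4(k-2))$, which is even because $8\mid n(n-2)$.

Thus $y\in\Lambda_2$ by Lemma 10(a). The case $3\mid n$, $3\nmid k$ is excluded by hypothesis, so $H$ is balanced by Lemma 10(b). Theorem 1 completes $\mathcal P$ to the required system.

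**Part (c).** The cyclic and strictly cyclic statements are the case $k=4$ of (b).

For the rotational statement, change notation so that the points are $\mathbb Z_n\cup\{\infty\}$, with $n\equiv1,3\pmod6$. By the proof of (a), there is a cyclic $S(2,3,n)$, say $\mathcal D$, whose base blocks include $\{0,1,3\}$ and $\{0,4,9\}$.

Replacing a base block of $\mathcal D$ by its negative gives another cyclic triple system. If $3\mid n$, at least two base blocks have $s\ne0$. We may therefore choose the signs so that $s$ sums to zero over the base blocks of the orbits of length $n$.

Take the blocks $T+\infty$ for $T\in\mathcal D$, and put $H=\binom{\mathbb Z_n}3\setminus\mathcal D$. All triples of $H$ are free, and every pair has degree $n-3$. Hence $\operatorname{sh}([H])/2$ is integral. Its coefficient sum is $(n-1)(n-3)/4$, a multiple of $6$.

If $3\mid n$, negation shows that $s$ sums to zero over all free triple orbits. Our choice of signs then gives $s([H])=0$. By Lemma 10, $H$ is balanced, and Theorem 1 supplies the remaining blocks. ∎
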